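\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\d{\partial}
\def\ep{\varepsilon}
\def\bc{\mathbf c}
\def\Q{\mathbb Q}
\def\mA{\mathcal A}
\def\mK{\mathcal K}
\def\mN{\mathcal N}
\def\mP{\mathcal P}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}

\begin{document}

\title[Global Stability of Dirichlet's Ellipsoids]{The Global Stability of Dirichlet's Ellipsoids: Liquid Sheets and Jets in Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Free boundary Euler equations, affine motion, global existence, paralinearization.}

\begin{abstract}
Dirichlet found that a drop of ideal incompressible liquid can move through a family of ellipsoids. In the absence of forces, the irrotational motions of this kind spread into thin sheets or jets.

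We prove that those which expand in two directions are nonlinearly stable for all time under irrotational perturbations that are small in a Sobolev norm. No symmetry is assumed. Hence the three-dimensional free boundary Euler equations with a bounded fluid domain have an open set of irrotational data with global smooth solutions. We also prove that the stretching jet is globally stable among axisymmetric flows. The proof is a paralinearization based on orthogonal polynomials, uniform in the thickness of the drop.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In a memoir printed in 1860, Dirichlet \cite{D} showed that a body of ideal liquid can move by linear maps, so that it is an ellipsoid at every instant. When no force acts, these motions exist for all time, and the irrotational ones become ever longer and thinner \cite{O,LH,S}. Does a drop that starts near such a motion also exist for all time?

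For a gas the answer is yes \cite{HJ,SS}. For a liquid the question has, to our knowledge, remained open, and no open set of irrotational data with a bounded fluid domain was known to give global smooth solutions. We answer it here for sheets and for axisymmetric jets.

Let $B\subset\R^3$ be the unit ball, $S=\d B$ and $\varrho=1-|y|^2$. The particle with label $y\in\overline B$ has position $\chi(t,y)$ and pressure $p(t,y)$. Without gravity and surface tension, the Euler equations read
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\chi_{tt}+(\nabla\chi)^{-\top}\nabla p=0&&\text{in }B,\\
&\det\nabla\chi=1&&\text{in }B,\\
&p=0&&\text{on }S.
\end{aligned}\right.
\end{equation}
The liquid occupies $\Omega(t)=\chi(t,B)$ and has velocity $u=\chi_t\circ\chi^{-1}$. The flow is irrotational if $\nabla_xu=\nabla\chi_t(\nabla\chi)^{-1}$ is symmetric. Dirichlet's solutions are
\begin{equation}\label{affine}
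\chi_A=A(t)y,\quad p_A=\frac\lambda2\varrho,\qquad
\ddot A=\lambda A^{-\top},\quad \lambda=\frac{\tr\big((\dot AA^{-1})^2\big)}{|A^{-1}|^2},
\end{equation}
where $\det A=1$ and $|\cdot|$ is the Euclidean norm of a matrix. The speed $|\dot A|$ is constant. We take $t=1$ as the initial time.

\subsection{Main results}
Fix an irrotational solution of \eqref{affine} of one of the following types. To each type we attach a diagonal matrix $b(t)$ and a number $\ep(t)$, which is comparable to the aspect ratio of the ellipsoid.
\begin{itemize}
\item[\bf(S)] \emph{Sheet.} $\dot A(t)$ converges as $t\to\infty$ to a matrix $A_\infty$ of rank two. Set $b=tI$ and $\ep=t^{-3}$.
\item[\bf(J)] \emph{Jet.} $A=\diag(a^{-1/2},a^{-1/2},a)$ with $\dot a(1)>0$. Set $b=\diag(t^{-1/2},t^{-1/2},t)$ and $\ep=t^{-3/2}$.
\end{itemize}
On the data $(\chi,\chi_t)|_{t=1}=(\chi_0,\chi_1)$ we impose:
\begin{itemize}
\item[\bf(A1)] $\chi_0,\chi_1\in C^\infty(\overline B)$, $\det\nabla\chi_0=1$, and $\nabla\chi_1(\nabla\chi_0)^{-1}$ is symmetric and trace free;
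\item[\bf(A2)] in case (J) only, $\chi_0$ and $\chi_1$ are axisymmetric, that is, they commute with every orthogonal map fixing $e_3$.
\end{itemize}

\begin{theorem}[Global existence and stability]\label{thm:main}
For every $k\ge3$ there are $N_0\in\mathbb N$ and $\mathsf d_0,C>0$, depending only on $A$ and $k$, with the following property. Suppose that {\rm(A1)--(A2)} hold and
\[
\mathsf d:=\|\chi_0-A(1)y\|_{H^{N_0}(B)}+\|\chi_1-\dot A(1)y\|_{H^{N_0}(B)}\le \mathsf d_0 .
\]
Then \eqref{euler} has a unique smooth solution on $[1,\infty)\times\overline B$. For every $t\ge1$ the map $\chi(t)$ is an embedding, and
\begin{equation}\label{mainest}
\|b^{-1}(\chi-\chi_A)\|_{C^k}+t\|b^{-1}\d_t(\chi-\chi_A)\|_{C^k}+\ep^{-2}\|p-p_A\|_{C^k}\le C\mathsf d .
\end{equation}
\end{theorem}

\begin{theorem}[Asymptotic shape]\label{thm:asym}
For these solutions $b^{-1}\chi$ converges in $C^k(\overline B)$ to a map $Z_\infty$. In case {\rm(S)}, $\nabla Z_\infty$ has rank two everywhere, and there is $x_\infty\in C^k(\overline B)$ with
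\begin{equation}\label{ballistic}
\|\chi(t)-tZ_\infty-x_\infty\|_{C^k}\le Ct^{-2}.
\end{equation}
In case {\rm(J)}, $Z_\infty$ is a volume preserving embedding, and \eqref{ballistic} holds for the axial component.
\end{theorem}

\begin{remark}
Let $A=\diag(a_1,a_2,a_3)$ with $a_i>0$ and $\dot A\neq0$. Then $\ddot a_i=\lambda/a_i>0$, so (S) holds whenever $\dot a_1(1),\dot a_2(1)\ge0$. If $\dot a_1(1)>0=\dot a_2(1)$, this applies in both directions of time, and all nearby solutions exist for $t\in\R$.

After a dilation, any domain close to $A(1)B$ in a sufficiently high norm has a volume preserving parametrization close to $A(1)y$, by Moser's construction \cite{DM}. Thus case (S) covers a full neighbourhood of the ellipsoid among smooth irrotational states $(\Omega,u)$.
\end{remark}

\begin{remark}
Assumption (A2) excludes a linear instability. Linearizing \eqref{affine} at a jet, the difference $e$ of the two short axes solves $\ddot e+\lambda a\,e=0$ with $\lambda a\sim\frac34t^{-2}$. It oscillates with amplitude $t^{1/2+o(1)}$, while the radius decays like $t^{-1/2}$. We do not treat perturbations with vorticity, or the other affine motions whose limiting velocity has rank one. The index $N_0$ is large and has not been optimized.
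\end{remark}

The ellipticity of the pressure equation degenerates as $t\to\infty$, and the curvature of the boundary is unbounded at the rim of the sheet and at the tips of the jet. Three facts allow us to cope with this.
\begin{itemize}
\item[$\bf1^\circ$] We measure regularity by polynomial degree on $B$. The resulting operators commute exactly with the system linearized at any ellipsoid, so all errors in the paralinearization are quadratic.
\item[$\bf2^\circ$] In this scale the pressure equation is coercive with a loss of one derivative, uniformly in $\ep$. The errors gain exactly one derivative.
\item[$\bf3^\circ$] As a result the energy of order $N$ grows at most like a power of $t$ \emph{independent of $N$}. An estimate with a fixed loss of derivatives shows that the acceleration of the perturbation decays, and interpolation closes the argument.
\end{itemize}

\subsection{Cylindrical jets}
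Our argument shares its general scheme with the work of Huang and Karakhanyan \cite{HK} on short time existence for infinite capillary jets, which extends the method of Alazard, Burq and Zuily \cite{ABZ}. They pull the problem back to a fixed domain, where the elliptic equation is degenerate and its model case is solved by Bessel functions. They paralinearize, pass to Alinhac's good unknown \cite{Al} and symmetrize. Finally they differentiate the system with an operator chosen to commute with its principal part, in place of $\langle D\rangle^s$.

We too paralinearize and symmetrize, but we need constants that survive as the thickness tends to zero, whereas in \cite{HK} the surface stays away from the axis. For an ellipsoid, orthogonal polynomials take the place of Fourier--Bessel modes. We build the paraproducts from them and apply these directly to \eqref{euler}.

\subsection{Historic remarks}
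The force-free ellipsoids were studied by Ovsyannikov \cite{O} and Longuet-Higgins \cite{LH}. Their linear stability is discussed in \cite{O,An}. Sideris \cite{S} analysed the long time behaviour of affine motions of both gases and liquids. Had\v zi\'c and Jang \cite{HJ} and Shkoller and Sideris \cite{SS} then proved nonlinear stability for gases. There the fluid expands in all directions, which incompressibility forbids.

Local well-posedness of \eqref{euler} is due to Lindblad \cite{L05} and Coutand and Shkoller \cite{CS07}; see \cite{IPTT} for sharp results. Global solutions are known for small waves on an unbounded ocean \cite{W,GMS,IP,AD}, where dispersion gives decay. For bounded drops there are extended lifespans near self-gravitating equilibria \cite{BMSW}. Singularities are constructed in \cite{CS14,LY}. For the dynamics of capillary jets near the cylinder, see \cite{SY}.

Several of our tools have earlier sources. That the Hodge projections of an ellipsoid preserve polynomials is classical, and Colin de Verdi\`ere and Vidal \cite{CV} use the commuting Legendre operator to study inertial waves. The symmetric operator of Section \ref{sec:energy} is a form of Lindblad's normal operator \cite{L03}. Lemma \ref{lem:ell} is in the spirit of Kohn and Nirenberg \cite{KN}. The interpolation in $3^\circ$ is borrowed from the study of Big Bang formation \cite{FRS}.

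\subsection{Organization of paper}
Section \ref{sec:pressure} rescales the system and estimates the pressure with a loss of derivatives. Section \ref{sec:para} contains the paralinearization, Proposition \ref{prop:para}. In Section \ref{sec:energy} we symmetrize and prove the a priori estimate, Theorem \ref{thm:energy}. The main theorems are proved in Section \ref{sec:cauchy}. Appendix \ref{app} is independent of the rest. It defines the operators $\Pi_n,\Lambda,\Q$, the multipliers $M$, and the norms $\|f\|_s=\|\Lambda^sf\|$ and $\|f\|_*=\|f\|_{20}$.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(B)$. Constants implied by $\lesssim$ may depend on $A$ and on the orders of the norms involved. They never depend on time.

\section{Pressure Estimates for Thin Domains}\label{sec:pressure}
The goal of this section is Proposition \ref{prop:low}. In Sections \ref{sec:pressure}--\ref{sec:energy}, $\chi$ is a smooth irrotational solution with data close to those of $\chi_A$,axisymmetric in case (J). \emph{A prime denotes $t\d_t$.}

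\subsection{The rescaled equation in the ball}
Set
\[
Y=\chi/t,\qquad Z=b^{-1}\chi,\qquad \pi=\ep^{-2}p,\qquad \bc=\ep(\nabla Y)^{-\top}.
\]
A subscript $A$ marks the value of a quantity on the affine solution. The perturbations are
\[
\zeta=Z-Z_A,\qquad \xi=Y-Y_A=t^{-1}b\,\zeta,\qquad \tilde\pi=\pi-\pi_A,\qquad\tilde\bc=\bc-\bc_A .
\]
Write $\{f,g,h\}=\nabla f\cdot(\nabla g\times\nabla h)$ and $b=\diag(b_1,b_2,b_3)$. Let $(i,j,l)$ be a cyclic permutation of $(1,2,3)$. Since $\det\nabla\chi=1$, the rows of $\bc$ are the divergence free fields
\[
\bc_i=\gamma_i\nabla Z^j\times\nabla Z^l,\qquad \gamma_i=\ep t\,b_jb_l .
\]
Here $\gamma=(1,1,1)$ in case (S) and $\gamma=(1,1,\ep)$ in case (J). In both cases $\ep t\le b_j$ for all $j$. The dynamic equation becomes
\begin{equation}\label{dyn}
(Y''+Y')^i=-\ep\,\bc_i\cdot\nabla\pi=-\ep\gamma_i\{\pi,Z^j,Z^l\}.
\end{equation}
Call the component $i$ \emph{free} if $b_i=t$. All components are free in case (S), and only the third in case (J). For a free component, $\zeta^i=\xi^i$ and $\ep\gamma_i=t^{-3}$.

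The matrices $L=t\nabla_xu$ and $H=t^2\nabla_x^2p$, viewed as functions of $(t,y)$, are symmetric. The chain rule gives
\begin{equation}\label{LH}
L\nabla Y=\nabla(Y+Y'),\qquad H\nabla Y=-\nabla(Y'+Y''),\qquad H_{ij}=\bc_i\cdot\nabla(\bc_j\cdot\nabla\pi).
\end{equation}
It follows that
\begin{equation}\label{Sigma}
L'=L-L^2-H,\qquad \bc'=\Sigma\bc,\qquad \Sigma:=(1+\ep'/\ep)I-L .
\end{equation}
As $\tr L=0$, the trace of the first identity is the pressure equation
\begin{equation}\label{press}
\tr H=\dv(\bc^\top\bc\nabla\pi)=-\phi,\qquad \phi:=\tr(L^2).
\end{equation}

The source $\phi$ contains no negative power of $\ep$. In case (S), rotate the labels so that $A_\infty e_1$ and $A_\infty e_2$ are independent. A symmetric matrix is determined by its trace and its values on two independent vectors. By \eqref{LH}, $L$ is therefore a fixed smooth function of $(\nabla Z,\nabla Z')$ wherever $\d_1Z\times\d_2Z\ne0$. In case (J), $b^{-1}Lb=b'b^{-1}+\nabla Z'(\nabla Z)^{-1}$, and $b'b^{-1}$ is constant. In both cases
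\begin{equation}\label{Phi}
\phi=\Phi(\nabla Z,\nabla Z'),
\end{equation}
with $\Phi$ smooth and independent of $t$.

\begin{lemma}\label{lem:back}
The pair $(\nabla Z_A,\nabla Z_A')$ stays in a compact subset of the domain of $\Phi$, and $\nabla Z_A''$ is bounded. Both $|\bc_A|$ and $\pi_A/\varrho$ lie between positive constants, and $\pi_A'/\varrho$ is bounded.
\end{lemma}
\begin{proof}
In case (S), $\nabla Z_A=A/t\to A_\infty$ and $\nabla Z_A'=\dot A-A/t$. In case (J), $\dot a$ is positive, increasing and bounded. So $a/t$ lies between positive constants and $(a/t)'$ is bounded. This proves the compactness and the claim on $\bc_A$, and bounds $\phi_A$ from above.

Since $L_AA/t=\dot A$ and $|\dot A|$ is a positive constant, $\phi_A=|L_A|^2$ is also bounded from below. By \eqref{press}, $\pi_A=\phi_A\varrho/(2|\bc_A|^2)$. Now \eqref{dyn} bounds the free components of $Z_A''$. In case (J) the others are explicit functions of $a/t$ and its derivatives. Differentiating the formula for $\pi_A$ completes the proof.
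\end{proof}

\subsection{Degenerate elliptic estimates}
For a sheet, $\bc$ tends to a matrix of rank one, and the surviving derivative is tangent to $S$ along the rim. The next estimate uses only this one derivative.

\begin{lemma}[Coercivity]\label{lem:coer}
If $\|\zeta\|_{C^2}$ is small, then every $q\in C^\infty(\overline B)$ vanishing on $S$ satisfies
\[
\|\nabla q\|_{-1}+\ep\|\nabla q\|\lesssim\|\bc\nabla q\|.
\]
\end{lemma}
\begin{proof}
The second term is bounded because $\ep\nabla q=(\nabla Y)^\top\bc\nabla q$. For the first, choose the longest row of $\bc_A$, and divide the corresponding row of $\bc$ by that length. We obtain a vector field $v$ within a small distance $\delta$ of a constant unit vector in $C^1$. Put $D=v\cdot\nabla$, so that $|Dq|\lesssim|\bc\nabla q|$. For $0<\alpha\le1$ let
\[
\mu=y\cdot v,\qquad w^2=\varrho+\mu^2,\qquad w_\alpha^2=w^2+\alpha .
\]
Then $D\mu=1+O(\delta)$ and $D\varrho=-2\mu$. Hence $D(w_\alpha^2)=O(\delta|\mu|)$, and
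\begin{equation}\label{hardy}
\dv(\mu v/w_\alpha^2)=(1+O(\delta))/w_\alpha^2 .
\end{equation}

\emph{Step 1.} Multiply \eqref{hardy} by $q^2$ and integrate by parts. Since $|\mu|\le w$, letting $\alpha\to0$ gives $\|q/w\|\lesssim\|Dq\|$.

\emph{Step 2.} We claim that $\|f/w\|\lesssim\|f\|_1$ for all $f\in C^\infty(\overline B)$. The fields $v-\mu y$ and
\[
U=\mu v-w^2y=\mu(v-\mu y)-\varrho y
\]
are tangent to $S$. By \eqref{form} and \eqref{tangent}, $\|w^{-1}U\cdot\nabla f\|\lesssim\|f\|_1$. Moreover $y\cdot\nabla w^2\le-2+Cw$, so
\[
\dv(w^2y/w_\alpha^2)=3w^2/w_\alpha^2+\alpha\,y\cdot\nabla w^2/w_\alpha^4\le C .
\]
With \eqref{hardy} this gives $\dv(U/w_\alpha^2)\ge\frac12w_\alpha^{-2}-C$. Multiplying by $f^2$ and integrating by parts,
\[
\|f/w_\alpha\|^2\lesssim\|f\|^2+\|f/w_\alpha\|\,\|f\|_1,
\]
which proves the claim.

\emph{Step 3.} For $i=1,2,3$ we decompose
\[
w^2\d_i=\varrho\,\d_i+\mu(\mu\d_i-y_iD)+\mu y_iD .
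\]
The field $\mu\d_i-y_iD$ is tangent to $S$. Apply this identity to $f$, multiply by $q/w_\alpha^2$ and integrate. The first two terms are $\lesssim\|q/w\|\,\|f\|_1$. In the third we integrate by parts and use \eqref{hardy}, which gives the bound $C(\|Dq\|+\|q/w\|)\|f/w\|$. As $\alpha\to0$, Steps 1 and 2 yield
\[
|\langle\d_iq,f\rangle|=|\langle q,\d_if\rangle|\lesssim\|Dq\|\,\|f\|_1 .
\]
The lemma follows by duality.
\end{proof}

\begin{lemma}\label{lem:ell}
Let $s\ge20$ be an integer, and let $\|\zeta\|_{C^{24}}$ be small, depending on $s$. If $g$ is smooth, $g|_S=0$ and $\dv(\bc^\top\bc\nabla g)=F$, then
\[
\|\nabla g\|_s\lesssim(1+\|\tilde\bc\|_{C^{s+3}})\|F\|_{C^{s+3}} .
\]
\end{lemma}
\begin{proof}
Let $\delta=\|\tilde\bc\|_{C^{23}}$ and $M=\Lambda^{s+1}$. We have $F=\dv G$ with $G=y\int_0^1F(\sigma y)\sigma^2\,d\sigma$. By Lemma \ref{lem:hodge}, $M\nabla g=\nabla q$ with $q|_S=0$. Put
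\[
U=\bc\nabla g,\qquad P=\|\bc\nabla q\|,\qquad \beta=\|F\|_{C^{s+3}}+\|\tilde\bc\|_{C^{s+3}}\|\nabla g\|_* .
\]
The same lemma shows that $M(\bc^\top U-G)$ is divergence free. Therefore
\[
\langle MU,\bc\nabla q\rangle=\langle MG-[M,\bc^\top]U,\nabla q\rangle .
\]
Lemma \ref{lem:coer} gives $\|\nabla q\|_{-1}\lesssim P$, and Lemma \ref{lem:prod} then gives
\[
\|MU-\bc\nabla q\|\lesssim\delta P+\beta,\qquad
\|MG-[M,\bc^\top]U\|_1\lesssim\delta\|MU\|+\beta\lesssim\delta P+\beta .
\]
Thus $P^2\lesssim(\delta P+\beta)P$, and $\|\nabla g\|_s=\|\nabla q\|_{-1}\lesssim\beta$. For $s=20$ the last term of $\beta$ is absorbed, so $\|\nabla g\|_*\lesssim\|F\|_{C^{23}}$. Inserting this in $\beta$ proves the general case.
\end{proof}

\subsection{Estimates with loss of derivatives}
Let $\xi^\sharp$ be the list of free components of $\xi$, and
\[
n_k(t)=\|\xi^\sharp\|_{C^k}+\|(\xi^\sharp)'\|_{C^k}.
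\]

\begin{proposition}\label{prop:low}
There is an integer $k_0$ with the following property. For each $k$ there are $\bar k\ge k$ and $\delta_k>0$ such that, at any time when $n_{k_0}\le\delta_k$,
\begin{equation}\label{low}
\|(\zeta,\zeta',\zeta'',\tilde\pi,\tilde\pi')\|_{C^k}+t^3\|(\xi^\sharp)''+(\xi^\sharp)'\|_{C^k}\lesssim n_{\bar k}+n_{\bar k}^{\bar k}.
\end{equation}
\end{proposition}
\begin{proof}
Call a function \emph{controlled} if it satisfies a bound of this form for every $k$. This property is preserved by spatial derivatives, sums and products.

\emph{Step 1: the radial component of a jet.} In case (J), write $y=(y_h,y_3)$. By symmetry $Z_h=\mathsf r\,y_h$ with $\mathsf r$ smooth. It does not vanish, since $\det\nabla Z=1$, and so it is positive by continuity. Also $\nabla_hZ^3=g\,y_h$, where
\[
g=\int_0^1(\Delta_h\xi^3)(\sigma y_h,y_3)\,\sigma\,d\sigma .
\]
The equation $\det\nabla Z=1$ reads
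\[
2\mathsf r^2+X\cdot\nabla(\mathsf r^2)=2/\d_3Z^3,\qquad X=\big(y_h,\,-|y_h|^2g/\d_3Z^3\big).
\]
If $n_3$ is small, then $\d_3Z^3$ is bounded below and $y\cdot X\ge0$. So the backward characteristics stay in $\overline B$. They are the curves $(\sigma y_h,\vartheta(\sigma,y))$, $0\le\sigma\le1$, where
\[
\d_\sigma\vartheta=-\sigma|y_h|^2\,(g/\d_3Z^3)(\sigma y_h,\vartheta),\qquad\vartheta(1,y)=y_3 .
\]
Integrating along them,
\begin{equation}\label{radial}
\mathsf r(y)^2-\frac ta=\int_0^1\Big(\frac1{a/t+\d_3\xi^3}-\frac ta\Big)\big(\sigma y_h,\vartheta(\sigma,y)\big)\,2\sigma\,d\sigma .
\end{equation}
The derivatives of $\vartheta$ in $y$ and $\log t$ solve linear equations in $\sigma$. Their coefficient is $O(n_3)$, and their sources are polynomials in derivatives of $g/\d_3Z^3$ and lower derivatives of $\vartheta$. By \eqref{radial} and Lemma \ref{lem:back}, $\zeta$ and $\zeta'$ are therefore controlled, and $\zeta''$ is controlled once $(\xi^\sharp)''$ is. In case (S) these statements are trivial. We fix $k_0\ge3$ so large that smallness of $n_{k_0}$ implies smallness of $\|(\zeta,\zeta')\|_{C^{24}}$.

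\emph{Step 2: the pressure.} By \eqref{press},
\[
\dv(\bc^\top\bc\nabla\tilde\pi)=F:=\phi_A-\phi-\dv\big((\bc^\top\bc-\bc_A^\top\bc_A)\nabla\pi_A\big).
\]
The function $F$ is controlled by \eqref{Phi} and Lemma \ref{lem:back}. Lemma \ref{lem:ell} and \eqref{embed} show that $\tilde\pi$ is controlled. Subtracting the affine version of \eqref{dyn}, we see that $t^3((\xi^\sharp)''+(\xi^\sharp)')$ is controlled. Hence so are $\zeta''$ and $F'$. Finally
\[
\dv(\bc^\top\bc\nabla\tilde\pi')=F'-\dv\big((\bc^\top\bc)'\nabla\tilde\pi\big),
\]
and Lemma \ref{lem:ell} applies once more.
\end{proof}

In the next two sections we assume, for a small $\delta$, that
\begin{equation}\label{hyp}
\|(\zeta,\zeta',\zeta'',\tilde\pi,\tilde\pi')\|_{C^{22}}\le\delta .
\end{equation}

\begin{lemma}\label{lem:point}
Under \eqref{hyp} there is $C_1$, depending only on $A$, such that
\[
|\bc|+|H|+|\Sigma|+|\Sigma'|\le C_1\ \text{ in }B,\qquad
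C_1^{-1}\le-y\cdot\nabla\pi\le C_1,\quad |\nabla\pi'|\le C_1\ \text{ on }S .
\]
\end{lemma}
\begin{proof}
The bounds on $\bc$ and $\pi$ follow from Lemma \ref{lem:back}. By \eqref{Sigma} it remains to bound $L$ and $H$. They are symmetric and have bounded traces, so it suffices to bound them on two uniformly independent vectors.

In case (S), use \eqref{LH} with $\d_1Y$ and $\d_2Y$. In case (J), off the axis, use $\d_3Y$ and the azimuthal unit vector $e_\theta$. These are orthogonal, and $|\d_3Y|\ge\d_3Z^3\gtrsim1$. Since $\nabla Y\,e_\theta=\ep\mathsf r\,e_\theta$, \eqref{LH} shows that $e_\theta$ is an eigenvector of $L$ and $H$. The eigenvalues are $1+(\ep\mathsf r)'/(\ep\mathsf r)$ and $-((\ep\mathsf r)'+(\ep\mathsf r)'')/(\ep\mathsf r)$, and both are bounded.
\end{proof}

\section{Paralinearization of the Lagrangian System}\label{sec:para}
Here we apply a multiplier $M=m(\Lambda)$ of the form \eqref{mult} to the equations. The multiplier does not depend on time, and all constants are uniform in its parameter $\kappa$. The result is Proposition \ref{prop:para}.

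\subsection{Paralinearization of Jacobians}
We consider smooth functions split as $f=f_0+\tilde f$, where the \emph{model part} $f_0$ is linear, and we set $f^M=M\tilde f$. A pressure is split as $\pi=\pi_0+\tilde\pi$, where $\pi_0$ is a multiple of $\varrho$ and $\tilde\pi|_S=0$. Using Lemma \ref{lem:hodge}, we define $\pi^M$ by $\nabla\pi^M=M\nabla\tilde\pi$ and $\pi^M|_S=0$.

\begin{lemma}\label{lem:jac}
Suppose that the model parts are bounded, and that $\tilde f,\tilde g,\tilde h,\nabla\tilde\pi$ are $O(\delta)$ in $\|\cdot\|_*$, with $\delta\le1$.
\begin{enumerate}
\item[(i)] The function
\[
M\big(\{\pi,f,g\}-\{\pi_0,f_0,g_0\}\big)-\{\pi^M,f,g\}-\{\pi,f^M,g\}-\{\pi,f,g^M\}
\]
has $L^2$ norm $\lesssim\delta(\|\nabla\pi^M\|_{-1}+\|f^M\|+\|g^M\|)$.
\item[(ii)] There is a vector field $R$, trilinear in the pairs $(f_0,\tilde f)$, $(g_0,\tilde g)$, $(h_0,\tilde h)$, with
\[
\|R\|_1\lesssim\delta(\|f^M\|+\|g^M\|+\|h^M\|).
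\]
Whenever $\{f,g,h\}=\{f_0,g_0,h_0\}$, it satisfies
\[
\dv R=\{f^M,g,h\}+\{f,g^M,h\}+\{f,g,h^M\}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Expand each factor into its model part and its \emph{blocks} $\Pi_n\tilde f$. The blocks of the pressure are the polynomials $\pi_{(n)}$ with $\nabla\pi_{(n)}=\Pi_n\nabla\tilde\pi$ and $\pi_{(n)}|_S=0$. All these series converge in $C^\infty(\overline B)$.

In each term containing a block, call the block of largest index \emph{leading}, with ties broken by position. Fix the leading position and the other two factors $\psi_1,\psi_2$. Let $\nu-1$ be the largest index among these two, with $\nu=1$ if both are model parts. Summing over the leading index produces a tail $\varphi$ of one of the series. Lemma \ref{lem:band} applies to $\varphi$, or to $\nabla\varphi$ if the pressure is leading.

The field $X=\nabla\psi_1\times\nabla\psi_2$ is a divergence free polynomial of degree at most $2\nu$. Also $\|\psi_i^M\|_{C^2}\le m(\nu)\|\psi_i\|_{C^2}$. By \eqref{markov}, a block of index $n$ is $O(\delta(1+n)^{-13})$ in $C^2$. Hence the numbers
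\[
\omega=\nu^7\|\psi_1\|_{C^2}\|\psi_2\|_{C^2}
\]
have sum $O(\delta)$ over all pairs that contain at least one block.

(i) Up to sign, the contribution of $(\varphi,\psi_1,\psi_2)$ is
\[
\big(M(X\cdot\nabla\varphi)-X\cdot\nabla\varphi^M\big)-\{\varphi,\psi_1^M,\psi_2\}-\{\varphi,\psi_1,\psi_2^M\}.
\]
If the pressure is leading, the first bracket is $[M,X]\cdot\nabla\varphi$. Parts (a) and (c) of Lemma \ref{lem:band} bound the contribution by $C\omega\|\nabla\pi^M\|_{-1}$. Otherwise one of the $\psi_i$ vanishes on $S$, so $X$ is tangent to $S$, and the bracket is $[M,X\cdot\nabla]\varphi$. Parts (b) and (c) give the bound $C\omega\|M\varphi\|$.

If both $\psi_i$ are model parts, the contribution is zero. Indeed $\psi_i^M=0$, and $X$ is constant in the first case and generates a rotation in the second.

(ii) To $(\varphi,\psi_1,\psi_2)$, taken in cyclic order, attach
\[
J_\varphi=\varphi X,\qquad R_\varphi=-[M,X]\varphi+\varphi\,(\nabla\psi_1^M\times\nabla\psi_2+\nabla\psi_1\times\nabla\psi_2^M).
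\]
Then $\dv J_\varphi=\{\varphi,\psi_1,\psi_2\}$ and
\[
\dv(MJ_\varphi+R_\varphi)=\{\varphi^M,\psi_1,\psi_2\}+\{\varphi,\psi_1^M,\psi_2\}+\{\varphi,\psi_1,\psi_2^M\}.
\]
By (a) and (c), $\|R_\varphi\|_1\lesssim\omega\|M\varphi\|$, and $R_\varphi=0$ if both $\psi_i$ are model parts. Let $J$ and $R$ be the sums of these fields. Then $\dv J=\{f,g,h\}-\{f_0,g_0,h_0\}$. If this vanishes, so does $\dv MJ$, by Lemma \ref{lem:hodge}.
\end{proof}

\subsection{The dynamic equation and the constraint}
For $g$ vanishing on $S$, define on vector fields the operator
\[
\mA_gW=(\dv W)\nabla g-\nabla(W\cdot\nabla g).
\]
We use $Z_A$ and $\pi_A$ as model parts, and set
\begin{equation}\label{unknowns}
\eta=M\xi,\qquad q=\ep\pi^M,\qquad W=\bc^\top\eta,\qquad \mK\eta=\bc\,\mA_\pi W+H\eta .
\end{equation}

\begin{proposition}\label{prop:para}
Under \eqref{hyp},
\begin{gather}
\eta''+\eta'+\bc\nabla q+\mK\eta=\mathfrak f,\qquad \|\mathfrak f\|\lesssim\delta(\|\nabla q\|_{-1}+\|\eta\|),\label{para1}\\
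\|\mK\eta\|\lesssim\|\eta\|+\ep\|\eta\|_1,\label{para2}\\
\|\Q W^{(n)}\|_1\lesssim\delta\sum_{h\le n}\|\eta^{(h)}\|,\qquad n=0,1,2,\label{para3}
\end{gather}
where the superscript $(n)$ stands for $(t\d_t)^n$.
\end{proposition}
\begin{proof}
Subtract from \eqref{dyn} its affine version and apply Lemma \ref{lem:jac}(i). Since $\gamma_i\le1$ and $\ep|M\zeta^j|=(\ep t/b_j)|\eta^j|\le|\eta^j|$, we obtain \eqref{para1} with $(\mK\eta)^i$ replaced by
\begin{equation}\label{Kform}
\ep\gamma_i\big(\{\pi,M\zeta^j,Z^l\}+\{\pi,Z^j,M\zeta^l\}\big).
\end{equation}
This is the $i$th component of the derivative of $\ep^2t\operatorname{cof}(t\nabla Y)\nabla\pi$ with respect to $Y$ in the direction $\eta$. The derivative of $\operatorname{cof}F$ in the direction $G$ is
\[
\tr(F^{-1}G)\operatorname{cof}F-F^{-\top}G^\top\operatorname{cof}F .
\]
As $\dv W=\tr(\bc^\top\nabla\eta)$, the vector \eqref{Kform} equals
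\[
(\dv W)\,\bc\nabla\pi-\bc(\nabla\eta)^\top\bc\nabla\pi=\bc\,\mA_\pi W+H\eta .
\]
In the last step we used $W\cdot\nabla\pi=\eta\cdot\bc\nabla\pi$ and \eqref{LH}. This proves \eqref{para1}.

Each term in \eqref{Kform} has the form $\pm\ep^2t^2b_l\,(\nabla Z^l\times\nabla\pi)\cdot\nabla\eta^j$ for some $j\ne l$, and the vector field is tangent to $S$. The coefficient $\ep^2t^2b_l$ equals $\ep$ except when $l=3$ in case (J). Apart from this exception, \eqref{para2} follows from \eqref{tangent}.

In the exceptional case the coefficient is $1$. By symmetry $\nabla Z^3\times\nabla\pi$ is azimuthal and vanishes on the axis, so it is a bounded multiple of $e_3\times y$. Since $M$ commutes with rotations, $(e_3\times y)\cdot\nabla\eta=e_3\times\eta$. This term is therefore $O(|\eta|)$.

Finally, $\{Z^1,Z^2,Z^3\}=\{Z_A^1,Z_A^2,Z_A^3\}$. Let $R$ be given by Lemma \ref{lem:jac}(ii), and put $\beta=\ep\det b=\gamma_ib_i/t$. Then
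\[
W=\beta\sum_iM\zeta^i\,\nabla Z^j\times\nabla Z^l,\qquad\text{so that}\qquad \Q W=\Q(\beta R).
\]
Differentiate this identity at most twice. By trilinearity and \eqref{hyp}, the bound of Lemma \ref{lem:jac}(ii) applies to every resulting term. Since $\beta M\zeta^i=\gamma_i\eta^i$, and $\beta,b_i,\gamma_i$ are powers of $t$, we obtain \eqref{para3}.
\end{proof}

\section{Symmetrized System and A Priori Estimates}\label{sec:energy}
Put $\mN(t)=\|\xi\|_N+\|\xi'\|_N$. This section proves the following bound.

\begin{theorem}\label{thm:energy}
There is $C_0\ge1$, depending only on $A$, with the following property. For every $N\ge8$ there are $\delta,C_N>0$ such that, if \eqref{hyp} holds on $[1,T]$, then
\[
\mN(t)\le C_N\,t^{C_0}\big(\|\xi(1)\|_{N+1}+\|\xi'(1)\|_N\big),\qquad1\le t\le T.
\]
\end{theorem}

\subsection{The pressure at top order}
The two terms in Lemma \ref{lem:coer} are effective below and above the degree $1/\ep$, respectively. One multiplier covers both ranges.

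\begin{lemma}\label{lem:top}
If \eqref{hyp} holds with $\delta$ small, depending on $N$, then $\ep\|\nabla\tilde\pi\|_{N-1}\lesssim\mN$.
\end{lemma}
\begin{proof}
Fix a time $t_0$. Apply Proposition \ref{prop:para} with $M=\Lambda^N(1+\kappa\Lambda)^{-1}$ and the constant $\kappa=\ep(t_0)$. At $t=t_0$,
\[
\|\eta\|+\|\eta'\|+\ep\|\eta\|_1\lesssim\mN .
\]
Let $P=\|\bc\nabla q\|$. Lemma \ref{lem:coer} and \eqref{para1}--\eqref{para2} give
\begin{equation}\label{acc}
\|\eta''+\bc\nabla q\|\lesssim\mN+\delta P .
\end{equation}
By \eqref{Sigma}, $W''=\bc^\top\big(\eta''+2\Sigma\eta'+(\Sigma'+\Sigma^2)\eta\big)$. Hence, by \eqref{para3} and \eqref{acc},
\[
|\langle\eta'',\bc\nabla q\rangle|\lesssim\|\Q W''\|_1\|\nabla q\|_{-1}+\mN P\lesssim(\mN+\delta P)P .
\]
Together with \eqref{acc} this gives $P^2\lesssim(\mN+\delta P)P$, so $P\lesssim\mN$. Now use Lemma \ref{lem:coer} and the identity $(\Lambda^{-1}+\ep)\nabla q=\ep\Lambda^{N-1}\nabla\tilde\pi$.
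\end{proof}

\subsection{Alinhac's good unknown and the energy}
If $g|_S=0$, integration by parts gives
\begin{equation}\label{sym}
\langle\mA_gW,U\rangle=-\int_S(y\cdot\nabla g)(y\cdot W)(y\cdot U)+\int_B\big(U\cdot\nabla g\,\dv W+W\cdot\nabla g\,\dv U\big).
\end{equation}
Thus $\mA_g$ is symmetric. It differentiates only along fields tangent to $S$, since
\[
(\mA_gW)_i=\sum_j\big((\d_ig\,\d_j-\d_jg\,\d_i)W_j-W_j\d_i\d_jg\big).
\]
By \eqref{tangent}, $\|\mA_gW\|\lesssim\|g\|_{C^2}\|W\|_1$. Let $W^0=W-\Q W$ be the divergence free part of $W$. By symmetry and \eqref{sym},
\begin{equation}\label{garding}
\langle\mA_gW,W\rangle=-\int_S(y\cdot\nabla g)(y\cdot W^0)^2+O\big(\|g\|_{C^2}\|\Q W\|_1\|W\|\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
In this proof $C$ depends only on $A$, and $C_N$ also on $N$. Take $M=\Lambda^N$ in \eqref{unknowns}. The good unknown is
\[
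V=\eta'+\Sigma\eta,\qquad\text{and it satisfies}\qquad W'=\bc^\top V .
\]
Equation \eqref{para1} becomes
\[
V'+\bc(\nabla q+\mA_\pi W)=\mathfrak f+(\Sigma-I)\eta'+(\Sigma'-H)\eta .
\]
Define
\[
E=\|V\|^2+\|\eta\|^2+\langle\mA_\pi W,W\rangle,\qquad
E_0=\mN^2+\int_S(y\cdot W^0)^2 .
\]
For $g=\pi$ and $g=\pi'$, the error in \eqref{garding} is at most $C_N\delta\mN^2$, by \eqref{para3}. If $\delta$ is small, Lemma \ref{lem:point} therefore gives
\[
C^{-1}E_0\le E\le CE_0,\qquad|\langle\mA_{\pi'}W,W\rangle|\le CE_0 .
\]
When we differentiate $E$, the terms $-2\langle\bc\,\mA_\pi W,V\rangle$ and $2\langle\mA_\pi W,W'\rangle$ cancel. What remains is
\[
E'\le CE_0+2\|\mathfrak f\|\,\|V\|+2\|\Q W'\|_1\|\nabla q\|_{-1}.
\]
Lemma \ref{lem:top} says that $\|\nabla q\|_{-1}\le C_N\mN$. By \eqref{para1} and \eqref{para3}, the last two terms are at most $C_N\delta\mN^2$. Choosing $\delta$ with $C_N\delta\le1$, we get $t\,\d_tE\le2C_0E$ with $C_0$ independent of $N$. It remains to integrate and to note that $E(1)\le C_N(\|\xi(1)\|_{N+1}+\|\xi'(1)\|_N)^2$.
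\end{proof}

\section{Cauchy Problem}\label{sec:cauchy}
We now prove Theorems \ref{thm:main} and \ref{thm:asym}. We use the following consequence of the local theory \cite{L05,CS07} and of the continuation criterion of \cite{IPTT}, which is the same in all Sobolev spaces of order greater than $5/2$.

\begin{theorem}[Local theory]\label{thm:local}
Consider a bounded, connected, smooth initial domain and a smooth divergence free velocity whose pressure satisfies $-\d_np>0$ on the boundary. Then the free boundary Euler equations have a unique smooth solution for a short time. It continues beyond a finite time $T$ provided that, up to time $T$,
\begin{itemize}
\item $u$ is bounded in $C^1$;
\item the boundary is bounded in $C^2$ and has a tubular neighbourhood of fixed width;
\item $-\d_np$ has a positive lower bound.
\end{itemize}
\end{theorem}

For small $\mathsf d$ the map $\chi_0$ is an embedding. The sign condition holds initially by Hopf's lemma, since $-\Delta_xp=|\nabla_xu|^2\not\equiv0$. The solution remains irrotational, and by uniqueness it keeps the symmetry in (A2).

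\subsection{Absence of self-intersections}
A perturbed sheet moves away from the ellipsoid by much more than its thickness, so injectivity requires an argument.

\begin{lemma}\label{lem:inj}
If $\det\nabla Z\ne0$ on $\overline B$ and $\|\zeta\|_{C^2}\le\delta$, with $\delta$ small and independent of $t$, then $Z$ is injective on $\overline B$.
\end{lemma}
\begin{proof}
In case (J), $Z$ is $C^1$ close to a uniformly invertible linear map on a convex set.

In case (S), let $\mathsf P$ be the orthogonal projection onto the plane spanned by $\d_1Z_A$ and $\d_2Z_A$. Let $e$ be a unit vector in the kernel of $\mathsf P\nabla Z_A$. Extend $\zeta$ to $\R^3$ with $C^2$ norm $O(\delta)$. The map $y\mapsto(\mathsf PZ(y),e\cdot y)$ is $C^2$ close to a uniformly invertible linear map, so it is a global diffeomorphism. Each level set of $\mathsf PZ$ is thus a single curve $y(\sigma)$ with $\d_\sigma y=e+O(\delta)$ and $\d_\sigma^2y=O(\delta)$.

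An arc of this curve with endpoints in $\overline B$ stays in $\{|y|\le2\}$, where $|y(\sigma)|^2$ is convex. Hence the arc lies in $\overline B$. Along it $\d_\sigma Z(y(\sigma))$ is nonzero and normal to the plane, so $Z$ takes different values at the endpoints.
\end{proof}

\subsection{Global existence}
\begin{proof}[Proof of Theorem \ref{thm:main}]
With the notation of Proposition \ref{prop:low}, set
\[
k_1=\max(k+1,22),\qquad k_2=\max(k_0,\bar k_1),\qquad k_3=\bar k_2 .
\]
Since $C_0$ does not depend on $N$, we can choose an integer $K>k_3$ such that $\theta=k_3/K$ satisfies $\theta C_0k_3\le1$. Let $N=2K+4$ and $N_0=N+2$.

Next choose $\delta_*\in(0,1)$ so small that the condition $n_{k_2}\le\delta_*$ has two consequences. First, \eqref{low} holds at the orders $k_1$ and $k_2$. Second, through \eqref{low} at order $k_1$, it implies \eqref{hyp} with the $\delta$ required in Theorem \ref{thm:energy} and Lemmas \ref{lem:point} and \ref{lem:inj}.

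Suppose that the solution exists on $[1,T]$ and that $D:=\sup_{[1,T]}n_{k_2}\le\delta_*$. Theorem \ref{thm:energy} and \eqref{embed} give $n_K\lesssim\mathsf d\,t^{C_0}$. Interpolating between $C^0$ and $C^K$, and using $D,\mathsf d\le1$,
\[
n_{k_3}\lesssim D^{1-\theta}\mathsf d^\theta t^{\theta C_0},\qquad n_{k_3}+n_{k_3}^{k_3}\lesssim D^{1-\theta}\mathsf d^\theta\,t .
\]
Now $(\xi^\sharp)''+(\xi^\sharp)'=t\,\d_t^2(t\xi^\sharp)$. So \eqref{low} at order $k_2$ yields
\[
\|\d_t^2(t\xi^\sharp)\|_{C^{k_2}}\lesssim D^{1-\theta}\mathsf d^\theta\,t^{-3}.
\]
One integration bounds $\xi^\sharp+(\xi^\sharp)'=\d_t(t\xi^\sharp)$, and a second bounds $\xi^\sharp$. We find $D\lesssim\mathsf d+D^{1-\theta}\mathsf d^\theta$, hence $D\le C\mathsf d$ with $C$ independent of $T$.

Take $\mathsf d_0$ so small that $C\mathsf d_0\le\delta_*/2$ and $n_{k_2}(1)\le\delta_*/2$. By continuity, $n_{k_2}\le C\mathsf d$ on the whole maximal interval $[1,T_*)$. Then \eqref{low} at order $k_1$ gives
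\begin{equation}\label{final}
\|(\zeta,\zeta',\zeta'',\tilde\pi,\tilde\pi')\|_{C^{k_1}}\lesssim\mathsf d,
\end{equation}
which implies \eqref{mainest}.

Suppose that $T_*<\infty$. By \eqref{final}, $\chi(t)$ converges in $C^3$ as $t\to T_*$. The limit has Jacobian one and is an embedding by Lemma \ref{lem:inj}. Together with \eqref{final} and Lemma \ref{lem:point}, this verifies the three conditions of Theorem \ref{thm:local}, a contradiction. So $T_*=\infty$.
\end{proof}

\subsection{Asymptotic behaviour}
\begin{proof}[Proof of Theorem \ref{thm:asym}]
For a free component, \eqref{dyn} reads $\chi^i_{tt}=-t^{-4}\{\pi,Z^j,Z^l\}$. By \eqref{final} this is $O(t^{-4})$ in $C^k$. Two integrations give \eqref{ballistic} for these components.

In case (S), $\det\nabla Z_\infty=\lim t^{-3}=0$, while $\nabla Z_\infty=A_\infty+O(\mathsf d)$. So the rank is two.

In case (J), $Z^3$ converges in $C^3$, so $\mathsf r$ converges uniformly by \eqref{radial}. Since $Z$ is bounded in $C^{k+1}$, it converges in $C^k$. The limit has Jacobian one and is $C^1$ close to an invertible linear map. It is therefore an embedding.
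\end{proof}

\appendix
\section{Paradifferential Calculus on the Ball}\label{app}
Let $\mP_n$ be the space of polynomials of degree at most $n$ on $\R^3$. Let $\Pi_n$ be the orthogonal projection of $L^2(B)$ onto $\mP_n\ominus\mP_{n-1}$. It acts componentwise on vectors and commutes with rotations. Set
\[
\Lambda=\sum_{n\ge0}(1+n)\Pi_n,\qquad\|f\|_s=\|\Lambda^sf\|,\qquad\|f\|_*=\|f\|_{20}.
\]
The Legendre operator
\[
\mathcal L=-\dv\big((I-y\otimes y)\nabla\big)=-\Delta+(y\cdot\nabla)(y\cdot\nabla+3)
\]
is symmetric on $C^\infty(\overline B)$ and preserves each $\mP_n$. Hence $\mathcal L\Pi_n=n(n+3)\Pi_n$, and
\begin{equation}\label{form}
\|f\|_1^2\approx\|f\|^2+\langle\mathcal Lf,f\rangle=\int_B\big(f^2+\varrho|\nabla f|^2+|y\times\nabla f|^2\big).
\end{equation}
If a vector field $X$ is tangent to $S$, then $|y\cdot X|\lesssim\varrho\|X\|_{C^1}$. The identity
\[
X\cdot\nabla f=\varrho\,X\cdot\nabla f+(y\cdot X)(y\cdot\nabla f)+(y\times X)\cdot(y\times\nabla f)
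\]
then gives
\begin{equation}\label{tangent}
\|X\cdot\nabla f\|\lesssim\|X\|_{C^1}\|f\|_1 .
\end{equation}

For $f\in\mP_n$, Markov's inequality on the ball states that $\|\nabla f\|_{C^0}\le n^2\|f\|_{C^0}$. It shows that $|f|\ge\frac12\|f\|_{C^0}$ on a set of measure $\gtrsim(1+n)^{-6}$. Therefore
\begin{equation}\label{markov}
\|f\|_{C^j}\lesssim(1+n)^{2j+3}\|f\|,\qquad f\in\mP_n .
\end{equation}
Summing over $n$ for the first bound, and using $\mathcal L^j$ for the second, we get
\begin{equation}\label{embed}
\|f\|_{C^j}\lesssim\|f\|_{2j+4},\qquad\|f\|_{2j}\lesssim\|f\|_{H^{2j}(B)} .
\end{equation}
A \emph{multiplier} is an operator
\begin{equation}\label{mult}
M=m(\Lambda),\qquad m(\ell)=\frac{\ell^r}{1+\kappa\ell},\qquad r\ge8,\quad0\le\kappa\le1 .
\end{equation}
By \eqref{embed} it preserves $C^\infty(\overline B)$. The logarithmic derivative $\ell\,\d_\ell m/m$ lies in $[r-1,r]$. The constants below depend on $r$ but not on $\kappa$.

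\begin{lemma}\label{lem:hodge}
The orthogonal projection $\Q$ of $L^2(B;\R^3)$ onto $\nabla H_0^1(B)$ commutes with every $\Pi_n$. Consequently $\Pi_n$ and $M$ preserve both the smooth divergence free fields and the gradients of smooth functions vanishing on $S$.
\end{lemma}
\begin{proof}
The map $g\mapsto\Delta(\varrho g)$ is injective on $\mP_{n-1}$, hence bijective. So if $W\in\mP_n^3$, then $\Q W=\nabla(\varrho g)\in\mP_n^3$ for some $g\in\mP_{n-1}$. Being self-adjoint, $\Q$ commutes with the projection onto $\mP_n^3$. Its kernel consists of the divergence free fields.
\end{proof}

\begin{lemma}\label{lem:band}
Let $\nu\ge1$, and let $f$ be smooth with $\Pi_nf=0$ for $1+n<\nu$.
\begin{enumerate}
\item[(a)] If $g\in\mP_{2\nu}$ and $s\in\{0,1\}$, then $\|[M,g]f\|_s\lesssim\nu^2\|g\|_{C^0}\|Mf\|_{s-1}$.
\item[(b)] If $X\in\mP_{2\nu}^3$ is divergence free and tangent to $S$, then
\[
\|[M,X\cdot\nabla]f\|\lesssim\nu^2\|X\|_{C^1}\|Mf\|.
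\]
\item[(c)] $m(\nu)\|f\|_{C^1}\lesssim\nu^7\|Mf\|_{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T$ be multiplication by $g$, or $X\cdot\nabla$. It raises degrees by at most $2\nu$, and it is symmetric or skew-symmetric. Hence $\Pi_jT\Pi_n=0$ for $|j-n|>2\nu$. For the remaining indices,
\[
\Pi_j[M,T]\Pi_n=\big(m(1+j)-m(1+n)\big)\Pi_jT\Pi_n .
\]
If $1+n\ge\nu$, then $1+j\le3(1+n)$, and the scalar factor is $O(\nu\,m(1+n)/(1+n))$. The norm of $T\Pi_n$ is at most $\|g\|_{C^0}$ in case (a). By \eqref{tangent} it is $\lesssim(1+n)\|X\|_{C^1}$ in case (b). For fixed $j-n$ the terms are orthogonal, and there are $O(\nu)$ values of $j-n$. This proves (a) and (b).

For (c), use $\|f\|_{C^1}\lesssim\|f\|_6$ and the fact that $m(\ell)/\ell^7$ is nondecreasing.
\end{proof}

\begin{lemma}\label{lem:prod}
Let $g=g_0+\tilde g$ with $g_0$ constant, and let $s\in\{0,1\}$. Then
\[
\|[M,g]f\|_s\lesssim\|\tilde g\|_*\|Mf\|_{s-1}+\|M\tilde g\|_s\|f\|_* .
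\]
In particular $\|gf\|_*\lesssim(|g_0|+\|\tilde g\|_*)\|f\|_*$.
\end{lemma}
\begin{proof}
Write $g_n=\Pi_n\tilde g$ and $f_n=\Pi_nf$, and use the subscripts $\ge n$ and $>n$ for the tails. Then
\[
[M,g]f=\sum_n[M,g_n]f_{\ge n}+\sum_n\big([M,f_n]g_{>n}+f_nMg_{>n}-m(1+n)f_ng_{>n}\big).
\]
Apply Lemma \ref{lem:band}(a) with $\nu=1+n$ to the commutators, and (c) to the last term. For the remaining term, multiplication by a $C^1$ function is bounded in $\|\cdot\|_s$ by \eqref{form}. The sums converge by \eqref{markov}. Taking $M=\Lambda^{20}$ and $s=0$ gives the product estimate.
\end{proof}

\end{document}
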